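\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}

\def\sO{\mathscr{O}}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathbb{O}}
\def\bbL{\mathbb{L}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\tB{\widetilde{B}}
\def\lra{\longrightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\newtheorem{defi}[prop]{Definition}

\title[Cosections on normal singularities]{Cosections and the Eisenbud--Mazur conjecture for normal singularities}
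\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $k$, we construct a normal, factorial, Gorenstein complex surface singularity whose ideal has a minimal generator in its $k$-th symbolic power. Thus the Eisenbud--Mazur conjecture fails for normal rings, and a cosection on a normal surface need not annihilate all obstructions.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

A moduli space is described near a point by its tangent space and its obstructions. A perfect obstruction theory on a scheme $Y$ places the obstructions in a sheaf $Ob_Y$, and from this one obtains a virtual cycle and a virtual structure sheaf \cite{BF}. Geometry often supplies a homomorphism $\sigma:Ob_Y\to\sO_Y$, called a cosection. Kiem and Li showed that the virtual cycle \cite{KLc} and the virtual structure sheaf \cite{KL} are then supported where $\sigma$ fails to be surjective.

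Both theorems rest on the fact that the \emph{reduced} obstruction cone lies in the kernel of $\sigma$. This comes down to the vanishing of $\sigma$ on the obstructions of curvilinear extensions. In \cite{KL} the nilpotents of the cone are then handled by d\'evissage. One would like to know when $\sigma$ vanishes on \emph{all} obstructions, since this is what allows one to replace the obstruction space by the kernel of $\sigma$. Some hypothesis on $Y$ is needed, and it is natural to hope that normality is enough.

This is a problem in commutative algebra. Write $\sO_{Y,y}=R/P$, where $(R,\fm)$ is the local ring of an affine space at the origin. If $Y$ is reduced, cosections annihilate all obstructions at $y$ if and only if
\begin{equation}\label{EM}
P^{(2)}\subset \fm P,
\end{equation}
where $P^{(k)}$ denotes the $k$-th symbolic power (Proposition \ref{p2.2}).

Eisenbud and Mazur \cite{EM} conjectured that \eqref{EM} always holds in characteristic zero. They were led to it by Mazur's study of evolutions of Galois deformation rings. They proved it for quasi-homogeneous and for licci ideals, among others, and gave counterexamples in positive characteristic. Further cases are due to H\"ubl \cite{Hub}, and a counterexample in mixed characteristic is due to Kurano and Roberts \cite{KR}. The inclusion $P^{(h+1)}\subset\fm P$ holds for a prime of height $h$ by \cite{HH,TY}. The conjecture is recorded as open in the survey \cite{DDGHN}.

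Our main result is the following.

\begin{theo}[Theorem \ref{t3.3}, Theorem \ref{t4.1}, Theorem \ref{t5.1}]\label{main}
Let $k\ge2$ and $d\ge 2$. There is a normal complex variety $Y$ of dimension $d$ with a closed point $y$ such that $\sO_{Y,y}=R/P$ is a Gorenstein unique factorization domain and
$$P^{(k)}\not\subset\fm P.$$
\end{theo}

For $k=2$ this contradicts the conjecture. The point of the theorem is that the ring is normal, and we know of no earlier normal counterexample in characteristic zero. One cannot get it by normalizing an arbitrary counterexample: a curve, for instance, becomes smooth.

The construction has three steps. First we find a finite dimensional noncommutative algebra $A$ and a potential $W$ which is critical to high order on $A$, but for which the Euler identity has no substitute. It is a Chern--Simons functional on a triangulated torus. Next we take the orbit of the free module $A^{\oplus r}$ in the space of tuples of matrices. The function $\tr W$ vanishes to order $k$ along the orbit closure. The main observation is that, for $r$ large, the normalization of this closure adds only large representations of the general linear group, and these vanish to high order at the origin. Hence a finite subscheme which detects that $\tr W$ is a minimal generator lifts to the normalization. Finally we pass to a Gorenstein surface through that subscheme.

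As an application, we obtain a factorial surface singularity on which \emph{every} perfect obstruction theory has a surjective cosection that is nonzero on an obstruction class (Corollary \ref{c6.1}).

Several ingredients are borrowed. The failure of Euler's identity as a source of pathological differentials goes back to Reiffen \cite{Rei}; see \cite{HZ} for potentials and \cite{Cor} for a related phenomenon in nilpotent Lie algebras. The Chern--Simons calculus for algebra extensions is Quillen's \cite{Qui}. The description of powers of the Euler class by cyclic orders appears in \cite{Igu}, and its link with cyclic homology in \cite{Bur}. The invariant theory of matrices is from \cite{Pro}.

\medskip

The paper is organized as follows. In \S\ref{sec2}, we relate cosections to symbolic powers and recall the invariant theory we need. In \S\ref{sec3}, we construct the potentials. In \S\ref{sec4}, we study the normalized orbit closure. In \S\ref{sec5}, we reduce to surfaces and prove Theorem \ref{main}. In \S\ref{sec6}, we return to cosections.

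\medskip

Throughout, schemes are of finite type over $\CC$, varieties are integral, and points are closed.

\section{Preliminaries}\label{sec2}

\subsection{Symbolic powers}\label{S2.1}

Let $(R,\fm)$ be either $\CC[z_1,\dots,z_e]$ localized at the origin or its completion. For an ideal $P\subset R$, let
$$P^{\langle k\rangle}=\{f\in R\mid \partial^\alpha f\in P\text{ for all }|\alpha|<k\}.$$
This is the kernel of the map $f\mapsto 1\otimes f$ from $R$ to the module of principal parts $((R/P)\otimes R)/\Delta^k$, where $\Delta$ is the ideal of the diagonal and the tensor product is completed if $R$ is complete. The map is linear, and its target is finite, for the action of $R$ on the second factor. Hence $P^{\langle k\rangle}$ commutes with completion. For a radical ideal $P$ of the localized polynomial ring, $P^{\langle k\rangle}=P^{(k)}$ by the Zariski--Nagata theorem (cf. \cite[\S2]{DDGHN}).

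The next lemma is how we will recognize minimal generators. Let $S$ be a polynomial ring over $\CC$ and $\fm_S$ the ideal of the origin.

\begin{lemm}\label{l2.1}
Let $\fb\subset S$ be an $\fm_S$-primary ideal, let $F\in S$ with $F\notin\fm_S\fb$, and let $k\ge2$. Let $B=R/P$. Suppose there are local homomorphisms of $\CC$-algebras
$$\widehat S\lra\widehat B\lra S/\fb$$
whose composition is the quotient map, and that the first one sends $\partial^\alpha F$ to zero for all $|\alpha|<k$. Then $P^{\langle k\rangle}\not\subset\fm P$.
\end{lemm}

\begin{proof}
We may assume that $R$ is complete. Lift the two maps to local homomorphisms $\varphi:\widehat S\to R$ and $\psi:R\to\widehat S$. By the chain rule, $\varphi(F)\in P^{\langle k\rangle}$.

Suppose $\varphi(F)\in\fm P$. Since $\psi(P)\subset\fb\widehat S$, we get $\psi\varphi(F)\in\fm_S\fb\widehat S$. The endomorphism $\psi\varphi$ is the identity modulo $\fb$, and the first derivatives of $F$ lie in $\fb$. By Taylor's formula,
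$$\psi\varphi(F)-F\in\fb^2\widehat S\subset\fm_S\fb\widehat S.$$
So $F\in\fm_S\fb$, which is a contradiction.
\end{proof}

\subsection{Cosections and obstructions}\label{S2.2}

Let $y$ be a point of a reduced scheme $Y$, with $\sO_{Y,y}=R/P$. Near $y$, a perfect obstruction theory is a map of complexes
$$\phi:E=[E^{-1}\to E^0]\lra\bbL_Y=[P/P^2\to\Omega_R\otimes R/P]$$
with $E^i$ free, such that $h^0(\phi)$ is bijective and $h^{-1}(\phi)$ is surjective \cite{BF}. The obstruction sheaf is $Ob_Y=h^1(E^\vee)$. Cosections near $y$ are the elements of $\Hom(Ob_Y,\sO_Y)=h^{-1}(E)$. Hence $\phi$ induces a surjection
\begin{equation}\label{e2.1}
\Hom(Ob_Y,\sO_Y)_y\lra h^{-1}(\bbL_Y)_y=P^{(2)}/P^2,\qquad \sigma\longmapsto F_\sigma.
\end{equation}

Let $D'\to D$ be a surjection of Artin local $\CC$-algebras whose kernel $J$ is killed by the maximal ideal, and let $R/P\to D$ be a local homomorphism. A lift $R\to D'$ induces a linear map $P/\fm P\to J$. Its composition with $\phi^{-1}|_y$ represents the \emph{obstruction class} $ob\in Ob_Y|_y\otimes J$. Thus $\sigma(ob)$ is the image of $F_\sigma$ in $J$.

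\begin{prop}\label{p2.2}
Fix any perfect obstruction theory near $y$. All cosections near $y$ annihilate all obstruction classes at $y$ if and only if $P^{(2)}\subset\fm P$.
\end{prop}

\begin{proof}
If $F_\sigma\in\fm P$, its image in $J$ is zero. If $F_\sigma\notin\fm P$, take $D'=R/(\fm P+\fm^s)$ and $D=R/(P+\fm^s)$. For large $s$, the image of $F_\sigma$ in $D'$ is nonzero by Krull's intersection theorem. The proposition now follows from the surjectivity of \eqref{e2.1}.
\end{proof}

\subsection{Invariants of matrices}\label{S2.3}

Let $T=\CC\langle x_1,\dots,x_n\rangle$ be the free algebra, $T_+$ the ideal generated by the $x_i$, and $[T,T]$ the span of the commutators. The cyclic derivative $\partial_i:T/[T,T]\to T$ is defined on a word $w$ by $\partial_iw=\sum_{w=ux_iv}vu$.

Let $V$ be a vector space of dimension $N$. The group $G=GL(V)$ acts on $\End(V)^n$ by conjugation. Let $S$ be the coordinate ring of $\End(V)^n$ and $X=(X_1,\dots,X_n)$ the generic matrices. For $W\in T$, we have
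\begin{equation}\label{e2.2}
d\,\tr W(X)=\sum_i\tr\bigl((\partial_iW)(X)\,dX_i\bigr).
\end{equation}

\begin{theo}[\cite{Pro}]\label{t2.3}
The ring $S^G$ is generated by the functions $\tr w(X)$, where $w$ runs over the nonempty words up to cyclic rotation. These satisfy no relation of degree at most $N$. Every $G$-equivariant polynomial map $\End(V)^n\to\End(V)$ is an $S^G$-linear combination of the maps $w(X)$, where $w$ is a possibly empty word.
\end{theo}

\section{Potentials of high order}\label{sec3}

This section provides the input for the construction.

\begin{defi}\label{d3.1}
A \emph{potential of order $k$} is an element $W\in T_+$, together with a two-sided ideal $I$ and a linear map $\lambda:T/[T,T]\to\CC$, such that
\begin{enumerate}
\item $T_+^L\subset I\subset T_+$ for some $L$;
\item $\partial_iW\in I^{k-1}$ for all $i$;
\item $\lambda(T_+I)=0$ and $\lambda(W)\neq0$.
\end{enumerate}
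\end{defi}

Such a $W$ cannot be weighted homogeneous, since Euler's identity would put it in $T_+I+[T,T]$. For $k=2$ there is a small example. It is all that is needed for \eqref{EM} and for \S\ref{sec6}.

\begin{exam}\label{x3.2}
Let $T=\CC\langle x,y\rangle$ and
$$W=\tfrac13x^3+\tfrac13y^3-\tfrac12xyxy,\qquad I=(x^2-yxy,\ y^2-xyx)+T_+^4.$$
The two binomials are $\partial_xW$ and $\partial_yW$. They are familiar from the algebras of quaternion type \cite{Erd}. Let $\lambda$ be $1$ on the words $x^3$, $y^3$, $xyxy$, $yxyx$, and $0$ on all other words.

For a nonempty word $w$, both $\lambda(wx^2)$ and $\lambda(wyxy)$ equal $1$ if $w=x$, and $0$ otherwise. The same holds with $x$ and $y$ exchanged. Since $\lambda$ is invariant under rotation and kills $T_+^5$, we get $\lambda(T_+I)=0$. Finally $\lambda(W)=1/6$.
\end{exam}

\begin{theo}\label{t3.3}
For every $k\ge2$ there is a potential of order $k$.
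\end{theo}

We first reduce the theorem to finding a cyclic cycle, by the method of \cite{Qui}. Let $q=k-1$. For an ideal $I\subset T_+$, let $A_+=T_+/I$ and
$$b'(a_1\otimes\cdots\otimes a_{j+1})=\sum_{i=1}^j(-1)^i\,a_1\otimes\cdots\otimes a_ia_{i+1}\otimes\cdots\otimes a_{j+1}.$$

\begin{lemm}\label{l3.4}
Let $\lambda:T\to\CC$ be a linear map vanishing on $I+[T,T]$. Let $c\in A_+^{\otimes(2q+1)}$ be invariant under cyclic rotation, with $b'c=0$. Suppose that $\lambda$ is nonzero on the image of $c$ under the multiplication map to $A_+$. Then there is $W\in T_+$ with $\partial_iW\in I^q$ for all $i$ and $\lambda(W)\ne0$.
\end{lemm}

\begin{proof}
Let $T'=\CC\langle x_1,\dots,x_n,y_1,\dots,y_n\rangle$, and let $D$ be the derivation of $T'$ with $Dx_i=y_i$ and $Dy_i=0$. The spaces $\Hom(A_+^{\otimes j},T')$ form a differential graded algebra, with product given by concatenation and differential $\delta\alpha=\alpha\circ b'$. For $\alpha$ of degree $2q+1$, let $\langle\alpha\rangle$ be the class of $\alpha(c)$ in $T'/[T',T']$. The assumptions on $c$ give
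\begin{equation}\label{e3.1}
\langle\delta\alpha\rangle=0,\qquad\langle\alpha\beta\rangle=\langle\beta\alpha\rangle.
\end{equation}

Choose a linear section $\rho:A_+\to T_+$. For a parameter $s$, put
$$\rho_s=s\rho,\qquad \omega_s=\delta\rho_s+\rho_s^2,\qquad\nabla=\delta+[\rho_s,\,\cdot\,].$$
The cochain $\omega_1(a,a')=\rho(a)\rho(a')-\rho(aa')$ takes values in $I$. Let $W\in T_+$ represent
$$\int_0^1\langle\rho\,\omega_s^q\rangle\,ds.$$

We have $\nabla\omega_s=0$, $D\omega_s=\nabla(D\rho_s)$ and $\frac{d}{ds}\omega_s=\nabla\rho$. By \eqref{e3.1}, $\langle\nabla\alpha\rangle=0$ for $\alpha$ of degree $2q$. Taking $\alpha=\rho\,\omega_s^j(D\rho_s)\omega_s^{q-1-j}$ gives
$$\langle\rho\,\omega_s^j\,\nabla(D\rho_s)\,\omega_s^{q-1-j}\rangle=\langle(D\rho_s)\,\omega_s^{q-1-j}(\nabla\rho)\,\omega_s^j\rangle.$$
Sum over $0\le j<q$ and add $\langle(D\rho)\omega_s^q\rangle$ to both sides. The result is
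$$D\langle\rho\,\omega_s^q\rangle=\frac{d}{ds}\langle(D\rho_s)\,\omega_s^q\rangle.$$
Hence $DW=\langle(D\rho)\,\omega_1^q\rangle$ in $T'/[T',T']$. The part of $T'/[T',T']$ which is linear in the $y_i$ is $\bigoplus_iy_iT$. In it, the left side is $\sum_iy_i\partial_iW$ and the right side lies in $\bigoplus_iy_iI^q$. Therefore $\partial_iW\in I^q$.

Finally, $\omega_s=s\omega_1+(s^2-s)\rho^2$ and $\lambda(I)=0$. So
$$\lambda(W)=\lambda\bigl(\rho^{2q+1}(c)\bigr)\int_0^1(s^2-s)^q\,ds\ \neq\ 0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.3}]
We construct $I$, $\lambda$ and $c$ as in Lemma \ref{l3.4}, with $I$ containing a power of $T_+$.

Fix a circle bundle with connection on the oriented torus $K=\RR^{2q}/\ZZ^{2q}$ whose first Chern class satisfies $c_1^q\neq0$. Divide $K$ into cubes of side $1/\nu$ and triangulate them in the standard way. Every vertex has at most $2^{2q+1}$ neighbors. Put $\epsilon=2^{-2q-3}$ and $\eta=\epsilon/10$, and measure angles in $\RR/\ZZ$. Take $\nu$ so large that every closed edge path with at most $2/\epsilon$ edges bounds a disc over which the integral of the Chern form has absolute value less than $\eta$.

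Choose a point $p_u$ in the fiber over each vertex $u$. For an oriented edge $uv$, let $\theta_{uv}\in[0,1)$ be the angle from the parallel transport of $p_u$ to $p_v$. We can arrange that
$$\epsilon\le\theta_{uv}\le1-\epsilon,\qquad\text{and hence}\qquad\theta_{uv}+\theta_{vu}=1.$$
Indeed, if we choose the points one at a time, the earlier neighbors of a vertex exclude arcs of total length at most $1/2$.

Call the sum of the $\theta_{uv}$ along an edge path its \emph{angle}. A closed path of angle at most $2$ has at most $2/\epsilon$ edges. By our choice of $\nu$,
\begin{equation}\label{e3.2}
\text{a nonempty closed path of angle $\le2$ has angle within $\eta$ of $1$ or of $2$.}
\end{equation}

Given a simplex, transport the points over its vertices to the fiber over one of them. The resulting points are distinct, and the positive arc from the point of $u$ to the point of $v$ has length within $\eta$ of $\theta_{uv}$. So the vertices acquire a cyclic order. Put $o(u,v,w)=1$ if the triple $(u,v,w)$ is in this cyclic order and $o(u,v,w)=-1$ otherwise. Then
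\begin{equation}\label{e3.3}
\theta_{uv}+\theta_{vw}+\theta_{wu}=\tfrac32-\tfrac12\,o(u,v,w)+\kappa(u,v,w),
\end{equation}
where $\kappa$ is, up to a fixed sign, the integral of the Chern form over the triangle. In particular $|\kappa|<\eta$. So the cyclic orders do not depend on the chosen vertex, and they are compatible with passing to faces.

A top simplex $\Sigma$ has an odd number of vertices, so its cyclic order orients it. Let $\sgn\Sigma=\pm1$ compare this with the orientation of $K$. We claim that
\begin{equation}\label{e3.4}
\sum_\Sigma\sgn\Sigma\neq0.
\end{equation}
The cochain $\theta-\frac12$ is alternating, and by \eqref{e3.3} its coboundary is $\kappa-\frac12o$. So $o$ is a cocycle representing $\pm2c_1$. The alternation of its $q$-th cup power represents $(\pm2c_1)^q$. The value of this alternation on a positively oriented top simplex $\Sigma$ is computed from the cyclic order alone. It therefore equals $e_q\sgn\Sigma$ for a constant $e_q$ depending only on $q$. Since $c_1^q\ne0$, this proves \eqref{e3.4}.

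Let $T$ be the free algebra with one generator $x_{uv}$ for each oriented edge. For a word $w$, put $\lambda(w)=1$ if $w$ is a nonempty closed path of angle less than $3/2$, and $\lambda(w)=0$ otherwise. Then $\lambda$ vanishes on $[T,T]$. Hence
$$I=\{a\in T_+\mid\lambda(Ta)=0\}$$
is a two-sided ideal on which $\lambda$ vanishes. It contains all words of length at least $2/\epsilon$.

If $o(u,v,w)=1$, replacing $x_{uw}$ by $x_{uv}x_{vw}$ in a closed path changes its angle by less than $\eta$, by \eqref{e3.3}. By \eqref{e3.2}, this does not change the value of $\lambda$. Thus
\begin{equation}\label{e3.5}
x_{uv}x_{vw}=x_{uw}\quad\text{in } A_+=T_+/I\qquad\text{whenever }o(u,v,w)=1.
\end{equation}

Now put
$$c=\sum_\Sigma\sgn\Sigma\sum_{(v_0,\dots,v_{2q})}x_{v_0v_1}\otimes x_{v_1v_2}\otimes\cdots\otimes x_{v_{2q}v_0},$$
where the inner sum runs over the $2q+1$ listings of the vertices of $\Sigma$ in cyclic order. This tensor is invariant under rotation. By \eqref{e3.5}, the $i$-th term of $b'$ omits the vertex $v_i$, with sign $(-1)^i$, for $1\le i\le 2q$. So $b'c$ is a combination of the tensors attached to the $(2q-1)$-simplices, each listed in cyclic order from a chosen vertex. The coefficient of such a tensor is the coefficient of the corresponding oriented simplex in the boundary of the fundamental cycle of $K$. Hence $b'c=0$.

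By \eqref{e3.5}, the product $x_{v_0v_1}\cdots x_{v_{2q}v_0}$ equals $x_{v_0v_1}x_{v_1v_0}$, on which $\lambda$ is $1$. So $\lambda$ takes the value $(2q+1)\sum_\Sigma\sgn\Sigma$ on the product of $c$. This is nonzero by \eqref{e3.4}, and Lemma \ref{l3.4} applies.
\end{proof}

\section{Normalized orbit closures}\label{sec4}

Fix a potential $(W,I,\lambda)$ of order $k\ge2$, with $T_+^L\subset I$, and an integer $r\ge L$. Let
$$A=T/I,\qquad V=A^{\oplus r},\qquad N=\dim V\ge L.$$
We use the notation $G$, $S$ and $X$ of \S\ref{S2.3}.

Left multiplication by $x_1,\dots,x_n$ on $V$ defines a point $\xi\in\End(V)^n$. For $a\in T$, we have $a(\xi)=0$ if and only if $a\in I$. Let $\OO=G\cdot\xi$ be the orbit of $\xi$. Its stabilizer is the group of units of $\End_A(V)$. Let $B$ be the coordinate ring of the closure of $\OO$, and $\tB$ its normalization. As $\OO$ is smooth, we have inclusions of rational $G$-modules
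$$B\subset\tB\subset\CC[\OO].$$
Finally, let $F=\tr W(X)\in S^G$. In this section we prove the following.

\begin{theo}\label{t4.1}
With the notation above,
\begin{enumerate}
\item $\partial^\alpha F$ maps to zero in $B$ for all $|\alpha|<k$;
\item there is an $\fm_S$-primary ideal $\fb\subset S$ with $F\notin\fm_S\fb$, such that the quotient map $S\to S/\fb$ factors through $\tB$.
\end{enumerate}
\end{theo}

By Lemma \ref{l2.1}, this already gives a normal singularity with $P^{(k)}\not\subset\fm P$.

We need two lemmas. The first says that normalization adds no small representations.

\begin{lemm}\label{l4.2}
For $j\le r$, every $G$-linear map $\End(V)^{\otimes j}\to\CC[\OO]$ has image in $B$.
\end{lemm}

\begin{proof}
By the trace pairing, such a map is the same as an equivariant morphism $\Phi:\OO\to\End(V^{\otimes j})$. We must extend $\Phi$ to a polynomial map on $\End(V)^n$. For a permutation $\pi$ of the $j$ factors and $a_1,\dots,a_j\in T$, we have the equivariant polynomial map
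\begin{equation}\label{e4.1}
X\longmapsto\pi\circ\bigl(a_1(X)\otimes\cdots\otimes a_j(X)\bigr).
\end{equation}
It suffices to show that $\Phi(\xi)$ is a linear combination of the values of these maps at $\xi$.

The operator $\Phi(\xi)$ commutes with $h^{\otimes j}$ for every unit $h$ of $\End_A(V)$. By density it does so for every $h\in\End_A(V)$. By polarization, it commutes with
\begin{equation}\label{e4.2}
\sum_{\pi}h_{\pi(1)}\otimes\cdots\otimes h_{\pi(j)},\qquad h_1,\dots,h_j\in\End_A(V).
\end{equation}

Let $e_1,\dots,e_r$ be the standard $A$-basis of $V$, and let $e=e_1\otimes\cdots\otimes e_j$. Given $m_1,\dots,m_j\in V$, define $h_i$ by $h_i(e_l)=\delta_{il}m_i$. Then \eqref{e4.2} sends $e$ to $m_1\otimes\cdots\otimes m_j$. So an operator which commutes with all the operators \eqref{e4.2} is determined by its value on $e$.

Since $\Phi(\xi)$ commutes with the torus that rescales $e_1,\dots,e_r$, we have
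$$\Phi(\xi)e\in\bigoplus_\pi Ae_{\pi(1)}\otimes\cdots\otimes Ae_{\pi(j)}.$$
This space is spanned by the values on $e$ of the operators \eqref{e4.1} at $X=\xi$. The lemma follows.
\end{proof}

The second lemma says that large representations vanish to high order at the origin. Choose a splitting $V=V_0\oplus\cdots\oplus V_{L-1}$ with $\bigoplus_{i\ge j}V_i=T_+^jV$ for all $j$. Let $\gamma(t)\in G$ act on $V_j$ by $t^j$. Each $\xi_i$ strictly raises the filtration, so
\begin{equation}\label{e4.3}
\lim_{t\to0}\gamma(t)\cdot\xi=0.
\end{equation}
In particular, every element of $S^G$ without constant term vanishes on $\OO$.

For $f\in\CC[\OO]$, let $v(f)$ be the order in $t$ of
$$f(g\gamma(t)\cdot\xi)\in\CC[G][t,t^{-1}].$$
This is a $G$-invariant valuation. By \eqref{e4.3}, it is at least $1$ on the entries of the $X_i$.

Fix a maximal torus and a Borel subgroup of $G$. The center of $G$ acts trivially on $\OO$, so every weight $\mu=(\mu_1,\dots,\mu_N)$ of $\CC[\OO]$ has $\sum\mu_i=0$. Let $|\mu|$ be the sum of the positive $\mu_i$.

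\begin{lemm}\label{l4.3}
If $f\in\tB$ is a weight vector of weight $\mu$, then $v(f)\ge|\mu|$.
\end{lemm}

\begin{proof}
Each matrix entry has weight zero or a root. So a monomial of weight $\mu$ has degree at least $|\mu|$, which proves the lemma for $f\in B$.

For $0\ne f\in\tB$, choose an equation $f^m+a_1f^{m-1}+\cdots+a_m=0$ with $a_i\in B$. Taking the component of weight $m\mu$, we may assume that $a_i$ has weight $i\mu$. Then for some $i\ge1$,
$$m\,v(f)\ge v(a_i)+(m-i)v(f)\ge i|\mu|+(m-i)v(f).$$
Hence $v(f)\ge|\mu|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
(1) The invariant $F$ has no constant term, so it vanishes on $\OO$. Let $Q\subset S$ be the ideal of $\OO$. For $a\in I$, the entries of $a(X)$ lie in $Q$. Since $\partial_iW\in I^{k-1}$, the first derivatives of $F$ lie in $Q^{k-1}$ by \eqref{e2.2}. So all derivatives of $F$ of order less than $k$ lie in $Q$.

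(2) By Lemma \ref{l4.3}, $v\ge0$ on $\tB$. Hence
$$\fa=\{f\in\tB\mid v(f)\ge L\}$$
is a proper $G$-stable ideal. Let $\fb$ be its inverse image in $S$. It contains $\fm_S^L$, so it is $\fm_S$-primary. We will show the following:
\begin{enumerate}
\item[(i)] the injection $S/\fb\to\tB/\fa$ is an isomorphism;
\item[(ii)] $F\notin\fm_S\fb$.
\end{enumerate}

For (i), let $U\subset\tB$ be an irreducible $G$-submodule with highest weight $\mu$. If $|\mu|\ge L$, a highest weight vector of $U$ lies in $\fa$ by Lemma \ref{l4.3}, and so $U\subset\fa$. If $|\mu|<L$, then $U$ is a quotient of
$$V^{\otimes|\mu|}\otimes(V^\vee)^{\otimes|\mu|}=\End(V)^{\otimes|\mu|},$$
and so $U\subset B$ by Lemma \ref{l4.2}. As $G$ is reductive, $\tB$ is the sum of such submodules. Thus $\tB=B+\fa$, which proves (i).

For (ii), define a linear map $\Lambda:S^G\to\CC$ by
$$\Lambda(1)=0,\qquad\Lambda(\tr w(X))=\lambda(w)\ \text{ for nonempty words }w,$$
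and by $\Lambda=0$ on products of two or more such traces. The map $\lambda$ vanishes on $T_+^{L+1}\subset T_+I$, so these rules make $\Lambda$ zero in degrees greater than $L$. In degrees at most $L\le N$, the traces satisfy no relation by Theorem \ref{t2.3}. So $\Lambda$ is well defined, and $\Lambda(F)=\lambda(W)\ne0$.

It remains to show that $\Lambda$ vanishes on $(\fm_S\fb)^G$. Let $S_1\subset S$ be the space of linear forms. The multiplication map $S_1\otimes\fb\to\fm_S\fb$ is surjective, and it stays so on $G$-invariants. Hence $(\fm_S\fb)^G$ is spanned by the functions $\tr(X_i\Phi)$, where $\Phi:\End(V)^n\to\End(V)$ is an equivariant polynomial map with entries in $\fb$. By Theorem \ref{t2.3}, we can write
$$\Phi=a(X)+\sum_lf_l\,a_l(X),\qquad a,a_l\in T,$$
where the $f_l$ are invariants without constant term. The $f_l$ vanish on $\OO$, so
$$\Phi(g\gamma(t)\cdot\xi)=g\,\gamma(t)\,a(\xi)\,\gamma(t)^{-1}g^{-1}.$$
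The left side is divisible by $t^L$, because the entries of $\Phi$ lie in $\fb$. On the right side, no power of $t$ higher than $t^{L-1}$ occurs. Hence $a(\xi)=0$, that is, $a\in I$. Therefore
$$\Lambda(\tr(X_i\Phi))=\lambda(x_ia)=0.$$
This proves (ii) and the theorem.
\end{proof}

\section{Normal Gorenstein surfaces}\label{sec5}

By a \emph{fat point} of a variety we mean a closed subscheme supported at a single point. Lemma \ref{l2.1} allows us to replace $\Spec\tB$ by any variety over it to which the fat point $\Spec S/\fb$ lifts. We use this freedom to prove the following, which is Theorem \ref{main}.

\begin{theo}\label{t5.1}
For all $k,d\ge2$, there is a normal variety $Y$ of dimension $d$ with a point $y$ such that $\sO_{Y,y}$ is a Gorenstein unique factorization domain and $P^{(k)}\not\subset\fm P$ for every presentation $\sO_{Y,y}=R/P$.
\end{theo}

We do not know that $\tB$ is Cohen--Macaulay, so a hypersurface section may have to be normalized. The next lemma shows that a fat point survives this if the hypersurface has high multiplicity.

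\begin{lemm}\label{l5.2}
Let $Z$ be a fat point of a normal affine variety $Y$ of dimension $m\ge3$. Then the inclusion of $Z$ factors through a morphism $Y'\to Y$, where $Y'$ is a normal affine variety of dimension $m-1$.
\end{lemm}

\begin{proof}
Let $y$ be the support of $Z$. Choose a projective resolution $p:Y^+\to Y$ such that $\fm_y\sO_{Y^+}=\sO(-E)$ for an effective divisor $E$.

We first show that for large $s$, the map $\Gamma(\sO_Y)\to\Gamma(\sO_Z)$ factors through a ring homomorphism
\begin{equation}\label{e5.1}
\Gamma(\sO_{sE})\lra\Gamma(\sO_Z).
\end{equation}
By normality and the theorem on formal functions, $\widehat\sO_{Y,y}=\varprojlim\Gamma(\sO_{jE})$. The kernels $K_j$ of the maps $\widehat\sO_{Y,y}\to\Gamma(\sO_{jE})$ decrease and have zero intersection. By Chevalley's lemma, some $K_j$ lies in the ideal of $Z$. All terms of the inverse system are finite dimensional. So for large $s$, the image of $\Gamma(\sO_{sE})$ in $\Gamma(\sO_{jE})$ equals the image $\widehat\sO_{Y,y}/K_j$ of the limit. This gives \eqref{e5.1}.

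The line bundle $\sO(-sE)$ is globally generated. By Bertini's theorem, it has a section whose zero divisor $H$ is smooth and has no component inside the exceptional locus of $p$. We have exact sequences
\begin{gather}
0\lra\sO_{Y^+}\lra\sO_{Y^+}(sE)\lra\sO_{sE}(sE)\lra0,\label{e5.2}\\
0\lra\sO_{sE}(sE)\lra\sO_{sE}\lra\sO_{sE\cap H}\lra0.\label{e5.3}
\end{gather}

Let $a\ge0$. Since $p$ is birational and $-E$ is $p$-nef, the relative Kawamata--Viehweg vanishing theorem gives $R^ip_*\omega_{Y^+}(-aE)=0$ for $i>0$. By local duality for $p$, the group $H^i_E(Y^+,\sO(aE))$ is the Matlis dual of the completion of $R^{m-i}p_*\omega_{Y^+}(-aE)$ at $y$. So it vanishes for $i<m$.

Take cohomology with supports in $E$ of \eqref{e5.2}. As $m\ge3$, we find that $H^i(\sO_{sE}(sE))=0$ for $i=0,1$. Then \eqref{e5.3} gives $\Gamma(\sO_{sE})\cong\Gamma(\sO_{sE\cap H})$. Together with \eqref{e5.1}, this yields a factorization
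$$\Gamma(\sO_Y)\lra\Gamma(\sO_H)\lra\Gamma(\sO_{sE\cap H})\cong\Gamma(\sO_{sE})\lra\Gamma(\sO_Z).$$

The scheme $\Spec\Gamma(\sO_H)$ is the Stein factorization of $H\to Y$. It is normal because $H$ is smooth. It has pure dimension $m-1$ because no component of $H$ is contracted. We let $Y'$ be the component to which $Z$ maps.
\end{proof}

\begin{lemm}\label{l5.3}
Let $Z$ be a fat point of a normal affine surface $Y$. Then the inclusion of $Z$ factors through a morphism $Y'\to Y$, where $Y'$ is a normal Gorenstein surface.
\end{lemm}

\begin{proof}
Let $C=\Gamma(\sO_Y)$, let $J\subset C$ be the ideal of $Z$, and let $\omega$ be the canonical module. Let $U$ be the smooth locus of $Y$ with the support of $Z$ removed. Its complement is finite. The module $J\cdot\Hom_C(\omega\otimes\omega,C)$ generates $\omega^{-2}$ on $U$. By Bertini's theorem, it contains an element $\beta$ whose zero divisor on $U$ is smooth.

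Make $C'=C\oplus\omega$ a ring by
$$(a,w)(a',w')=\bigl(aa'+\beta(w\otimes w'),\ aw'+a'w\bigr).$$
It is commutative and associative, because it is torsion free over $C$ and has these properties at the generic point. It is Cohen--Macaulay, because it is reflexive over a normal surface. Over $U$ it is a double cover with smooth branch divisor. Hence $C'$ is normal by Serre's criterion.

The pairing $C'\times C'\to\omega$ given by the second component of the product identifies $C'$ with $\Hom_C(C',\omega)$, since $\End_C(\omega)=C$. So the canonical module of $C'$ is free, and $C'$ is Gorenstein.

Since $\beta$ takes values in $J$, the map $(a,w)\mapsto a$ is a ring homomorphism $C'\to C/J$. We let $Y'$ be the component of $\Spec C'$ to which $Z$ maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5.1}]
Choose a potential of order $k$ by Theorem \ref{t3.3}. By Theorem \ref{t4.1}, $Z=\Spec S/\fb$ is a fat point of the normal affine variety $\Spec\tB$. This variety is singular by Lemma \ref{l2.1}, so its dimension is at least $2$.

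Any lift of a fat point is again a closed embedding. So we may apply Lemma \ref{l5.2} until we reach a surface, and then apply Lemma \ref{l5.3}. We obtain a normal Gorenstein surface $Y_1$ with a point $y_1$ and local homomorphisms
\begin{equation}\label{e5.4}
\widehat S\lra\widehat\sO_{Y_1,y_1}\lra S/\fb.
\end{equation}
They satisfy the assumptions of Lemma \ref{l2.1}, because $S\to\sO_{Y_1,y_1}$ factors through $B$.

By a theorem of Parameswaran and van Straten \cite{PvS}, every normal complex surface singularity is analytically isomorphic to a point of an algebraic surface whose local class group is generated by the canonical class. Apply this to $(Y_1,y_1)$ and call the result $(Y_2,y_2)$, shrinking $Y_2$ so that it is normal. It is Gorenstein at $y_2$, so $\sO_{Y_2,y_2}$ is a unique factorization domain.

Let $Y=Y_2\times\mathbb{A}^{d-2}$ and $y=(y_2,0)$. Then $\sO_{Y,y}$ is a Gorenstein unique factorization domain, and its completion is a power series ring over $\widehat\sO_{Y_1,y_1}$. So the maps \eqref{e5.4} give maps of the same kind for $\widehat\sO_{Y,y}$. The theorem follows from Lemma \ref{l2.1}.
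\end{proof}

\section{Application to cosections and evolutions}\label{sec6}

Let $(Y,y)$ be the surface of Theorem \ref{t5.1} for $k=d=2$.

\subsection{Surjective cosections}

A smooth point has an obstruction theory with $Ob_Y=0$. At $y$, by contrast, no choice of obstruction theory avoids a surjective cosection.

\begin{coro}\label{c6.1}
Every perfect obstruction theory on $Y$ has, near $y$, a surjective cosection $\sigma$ which is nonzero on an obstruction class at $y$. In particular, the kernel of $\sigma|_y$ is not an obstruction space for $Y$.
\end{coro}

\begin{proof}
By Proposition \ref{p2.2}, there are a cosection $\sigma$ and an obstruction class $ob$ with $\sigma(ob)\ne0$. Then $\sigma|_y\ne0$, so $\sigma$ is surjective near $y$.
\end{proof}

On the normal cone $\Spec\bigoplus P^i/P^{i+1}$, this cosection is the function $F_\sigma\in P/P^2$. It is nilpotent by \cite[\S4]{KLc}, and yet it is nonzero on the fiber over $y$. So the reduced support in the cone reduction of \cite{KLc,KL} cannot be replaced by the cone itself, even over a single point of a factorial surface.

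\subsection{Evolutions}

An \emph{evolution} of a local $\CC$-algebra $C$ is a surjection $C'\to C$ of local $\CC$-algebras such that $\Omega_{C'}\otimes C\to\Omega_C$ is an isomorphism \cite{EM}. It is trivial if $C'\to C$ is an isomorphism.

\begin{coro}\label{c6.2}
The two-dimensional Gorenstein unique factorization domain $\sO_{Y,y}$ has a nontrivial evolution.
\end{coro}

\begin{proof}
We follow \cite{EM}. Choose $f\in P^{(2)}\setminus\fm P$ and complete it to a minimal set of generators of $P$. Let $P'$ be the ideal generated by the other generators. Then $P'\neq P$. Since $df\in P\,\Omega_R$, the map $R/P'\to R/P$ is an evolution.
\end{proof}

\begin{rema}\label{r6.3}
The surfaces in Theorem \ref{t5.1} cannot have rational singularities. By \cite{Wahl}, a minimally embedded rational surface singularity is defined by equations with linearly independent quadratic parts. For such a singularity $P^{(2)}\subset P\cap\fm^3\subset\fm P$. We do not know whether \eqref{EM} holds for rational singularities of higher dimension, nor whether the varieties $\Spec\tB$ of \S\ref{sec4} have rational singularities.
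\end{rema}

\begin{thebibliography}{99}

\bibitem{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. \textbf{128} (1997).

\bibitem{Bur} D. Burghelea, \emph{The cyclic homology of the group rings}, Comment. Math. Helv. \textbf{60} (1985).

\bibitem{Cor} Y. Cornulier, \emph{On the Koszul map of Lie algebras}, Forum Math. \textbf{28} (2016).

\bibitem{DDGHN} H. Dao, A. De Stefani, E. Grifo, C. Huneke and L. N\'u\~nez-Betancourt, \emph{Symbolic powers of ideals}, Springer Proc. Math. Stat. \textbf{222} (2018).

\bibitem{EM} D. Eisenbud and B. Mazur, \emph{Evolutions, symbolic squares, and Fitting ideals}, J. Reine Angew. Math. \textbf{488} (1997).

\bibitem{Erd} K. Erdmann, \emph{Blocks of tame representation type and related algebras}, Lecture Notes in Math. \textbf{1428}, Springer, 1990.

\bibitem{HH} M. Hochster and C. Huneke, \emph{Fine behavior of symbolic powers of ideals}, Illinois J. Math. \textbf{51} (2007).

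\bibitem{HZ} Z. Hua and G. Zhou, \emph{Quasi-homogeneity of potentials}, J. Noncommut. Geom. \textbf{15} (2021).

\bibitem{Hub} R. H\"ubl, \emph{Evolutions and valuations associated to an ideal}, J. Reine Angew. Math. \textbf{517} (1999).

\bibitem{Igu} K. Igusa, \emph{Combinatorial Miller--Morita--Mumford classes and Witten cycles}, Algebr. Geom. Topol. \textbf{4} (2004).

\bibitem{KLc} Y.-H. Kiem and J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem{KL} Y.-H. Kiem and J. Li, \emph{Localizing virtual structure sheaves by cosections}, Int. Math. Res. Not. (2020).

\bibitem{KR} K. Kurano and P. Roberts, \emph{The positivity of intersection multiplicities and symbolic powers of prime ideals}, Compositio Math. \textbf{122} (2000).

\bibitem{PvS} A. J. Parameswaran and D. van Straten, \emph{Algebraizations with minimal class group}, Internat. J. Math. \textbf{4} (1993).

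\bibitem{Pro} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. \textbf{19} (1976).

\bibitem{Qui} D. Quillen, \emph{Algebra cochains and cyclic cohomology}, Publ. Math. IH\'ES \textbf{68} (1988).

\bibitem{Rei} H.-J. Reiffen, \emph{Das Lemma von Poincar\'e f\"ur holomorphe Differentialformen auf komplexen R\"aumen}, Math. Z. \textbf{101} (1967).

\bibitem{TY} S. Takagi and K. Yoshida, \emph{Generalized test ideals and symbolic powers}, Michigan Math. J. \textbf{57} (2008).

\bibitem{Wahl} J. Wahl, \emph{Equations defining rational singularities}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977).

\end{thebibliography}

\end{document}
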